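\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Err}{\mathcal{E}}
\title{Explicit approximation thresholds for MAX-$k$-EQUAL and MAX-$k$-CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the Unique Games Conjecture, De and Mossel determined the approximability of MAX-3-EQUAL and asked about higher arities. They also showed that Boolean MAX-$k$-CSP is hard to approximate beyond $(k+1)/2^k$ for odd $k$, and beyond $(k+2)/2^k$ for even $k$. The best known algorithm for large $k$, due to Bakshi (2026), has ratio $k/2^k$.

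We show that for every even $m\ge4$, hyperplane rounding of the generic semidefinite program is optimal for MAX-$m$-EQUAL at every completeness level, and that its ratio is $m/2^{m-1}$. Consequently the threshold of MAX-$k$-CSP is exactly $(k+1)/2^k$ for every odd $k\geq 3$.

For even $k\ge4$ we show that the bound $(k+2)/2^k$ is never tight. We give an algorithm and a dictatorship test which together place the thresholds of MAX-$k$-CSP and MAX-$(k+1)$-EQUAL at
$\bigl(k+2-\frac3k+O(k^{-3/2})\bigr)/2^k$.
\end{abstract}

\section{Introduction}

An instance of Boolean MAX-$k$-CSP is a weighted list of constraints, each a predicate of at most $k$ of the variables $x_1,\dots,x_n\in\{-1,1\}$. The value of an assignment is the fraction of the weight that it satisfies, and the value of the instance is the largest value of an assignment. In MAX-$k$-AND each constraint is a conjunction of $k$ literals. In MAX-$m$-EQUAL each constraint asks that $m$ literals agree. The literals in a constraint are on distinct variables, and the arity is a constant.

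Raghavendra~\cite{Rag} proved that, under Khot's Unique Games Conjecture (UGC)~\cite{Khot}, one generic semidefinite program (SDP) is optimal for all such problems. To extract an explicit ratio from this theorem one still has to solve an extremal problem in Gaussian space. De and Mossel~\cite{DM} did so for MAX-3-EQUAL using a theorem of Isaksson and Mossel~\cite{IM}, and obtained the ratio $0.796\ldots$ predicted by Zwick~\cite{Zwick}. They asked for the threshold of MAX-$m$-EQUAL when $m>3$, and in particular whether hyperplane rounding remains optimal.

The same paper, improving on Austrin and Mossel~\cite{AM}, shows that under the UGC MAX-$k$-AND is hard beyond $(k+1)/2^k$ for odd $k$ and beyond $(k+2)/2^k$ for even $k$. Chan~\cite{Chan} proved hardness $2k/2^k$ for MAX-$k$-CSP without the UGC. On the algorithmic side, Zwick~\cite{Zwick} obtained the optimal ratio $1/2$ for $k=3$. For large $k$, the ratio $0.44k/2^k$ of Charikar, Makarychev and Makarychev~\cite{CMM} was raised to $0.62k/2^k$ in~\cite{MM}. After Mulgund's solution of the Weak Simplex Conjecture~\cite{Mul1}, Makarychev~\cite{Mak} obtained $(1-o(1))k/2^k$, and Bakshi~\cite{Bak} obtained $k/2^k$ for $k\ge10$. These results fix the leading constant, but do not meet the hardness bound for any $k$.

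\subsection{Our contributions}

We call a problem \emph{approximable within $\alpha$} if for every $\epsilon>0$ some randomized polynomial time algorithm achieves $\alpha-\epsilon$ times the optimum in expectation. We call it \emph{UG-hard beyond $\alpha$} if, assuming the UGC, the ratio $\alpha+\epsilon$ is NP-hard for every $\epsilon>0$. A proof of the UGC has recently been announced~\cite{OAI}; we keep the conjecture as a hypothesis.

Let $V_m(\rho)$ be $2^m$ times the probability that $m$ standard Gaussians with all pairwise correlations equal to $\rho$ are all positive. Put
\[
s_m(c)=2^{1-m}\,V_m\Bigl(\frac{mc-1}{m-1}\Bigr),\qquad \frac1m\le c\le 1 .
\]
Our first theorem answers the question of De and Mossel for even arity.

\begin{theorem}\label{thm:equal}
Let $m\ge4$ be even, $c\in[1/m,1]$ and $\epsilon>0$.
\begin{enumerate}
\item On instances of MAX-$m$-EQUAL of value at least $c$, hyperplane rounding of the generic SDP has expected value at least $s_m(c)-\epsilon$. On all instances it approximates within $m/2^{m-1}$.
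\item Assuming the UGC, it is NP-hard to distinguish value at least $c-\epsilon$ from value at most $s_m(c)+\epsilon$. In particular, MAX-$m$-EQUAL is UG-hard beyond $m/2^{m-1}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:odd}
For every odd $k\ge3$, MAX-$k$-CSP is approximable within $(k+1)/2^k$. Hence the hardness bound of \cite{DM} is tight for odd $k$.
\end{corollary}

One would expect the bound of \cite{DM} to be tight for even $k$ too. Our main result shows that it is not, and finds the size of the discrepancy.

\begin{theorem}\label{thm:even}
For every even $k\ge4$ there are numbers $\Lambda_k^->k+1$ and $\Lambda_k^+<k+2$ such that each of MAX-$k$-AND, MAX-$k$-CSP and MAX-$(k+1)$-EQUAL is approximable within $\Lambda^-_k/2^k$ and UG-hard beyond $\Lambda^+_k/2^k$. Moreover,
\[
\Lambda_k^-\ge k+2-\frac3k-O(k^{-2}),\qquad \Lambda_k^+\le k+2-\frac3k+O(k^{-3/2}).
\]
\end{theorem}

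We do not determine the exact threshold for any single even $k$. For $k=4$ we do not claim to improve the ratio $0.33$ reported in~\cite{GLST}.

\medskip\noindent\textbf{Overview of proofs.}
The algorithm in Theorem~\ref{thm:equal} rests on Mulgund's comparison theorem~\cite{Mul2}. We apply it by conditioning on the common component of the Gaussians in a constraint, as in \cite{Bak,Mak}. We then use a convexity argument, together with the observation that the SDP value is never below $1/m$. Corollary~\ref{cor:odd} follows by a standard reduction. For $k\ge 9$ it could also be obtained by combining that reduction with Bakshi's estimate for a single clause.

Theorem~\ref{thm:even} needs new estimates on both sides. The algorithm is the noisy rounding of \cite{Bak}. We analyze it with an orthant inequality that has an additional Frobenius norm term, and this term lets us exploit the fact that an odd number of signs cannot sum to zero. For hardness we give up pairwise independence. We perturb the distribution of \cite{DM} in a direction that raises the completeness, and add correlations that penalize, to second order, every low-influence function that could profit from the change.

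\subsection{Organization}
Section~\ref{sec:prelim} collects the Gaussian tools. Sections~\ref{sec:eqtest} and~\ref{sec:andtest} construct the dictatorship tests, and Section~\ref{sec:ug} converts them into hardness results. Section~\ref{sec:alg} gives the algorithms. The new orthant inequality is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\one$ for the all-ones vector, $J=\one\one^T$, $|\cdot|$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. Constants in $O(\cdot)$ are absolute.

\subsection{Hermite expansions and noise operators}

Call $f:\R^n\to[-1,1]$ \emph{admissible} if it is measurable and odd. Its Hermite expansion is $f=\sum_{d\text{ odd}}f_d$, with $\sum_d\|f_d\|_2^2\le1$ in Gaussian space. We always write
\[
\ell=f_1,\qquad w=\|\ell\|_2^2\in[0,1].
\]
The noise operator is $T_\rho f(x)=\E f(\rho x+\sqrt{1-\rho^2}Z)=\sum_d\rho^df_d(x)$, where $Z$ is standard Gaussian. Hypercontractivity, applied to $f-\ell$, gives
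\begin{equation}\label{eq:hyper}
\|T_\rho f-\rho\ell\|_p\le(\rho\sqrt p)^3\qquad(p\ge2,\ 0\le\rho\sqrt p\le1).
\end{equation}

For a $k\times k$ correlation matrix $\Sigma$, let $X_1,\dots,X_k\in\R^n$ be centered and jointly Gaussian with $\E X_iX_j^T=\Sigma_{ij}I$. Define
\[
V(\Sigma,f)=\E\prod_{i=1}^k\bigl(1+f(X_i)\bigr),\qquad V^*(\Sigma)=\sup_{n,\ f\text{ admissible}}V(\Sigma,f).
\]
For $n=1$ and $f=\sgn$ we write $V(\Sigma)=2^k\Pr[X_1,\dots,X_k\ge0]$. Let $\Sigma_\rho$ be the $m\times m$ correlation matrix with all off-diagonal entries equal to $\rho$, so that $V_m(\rho)=V(\Sigma_\rho)$.

\subsection{Gaussian stability results}

\begin{theorem}[Isaksson and Mossel {\cite[Theorem 1.2]{IM}}]\label{thm:IM}
For $\rho\in[0,1]$ we have $V^*(\Sigma_\rho)=V_m(\rho)$.
\end{theorem}

The cited theorem treats sets, that is, $\pm1$-valued $f$. This suffices, because $V(\Sigma_\rho,f)=\E(1+T_{\sqrt\rho}f)^m$ is convex in $f$, and $f$ is the average over $s\in[-1,1]$ of the odd functions $\sgn(f(x)-s\sgn x_1)$.

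\begin{theorem}[Mulgund {\cite[Theorem 1.1]{Mul2}}; see also {\cite[Corollary 4.1]{JLTW}}]\label{thm:Mul}
Let $G$ be an $m\times m$ correlation matrix, $\xi\sim N(0,G)$ and $\xi'\sim N(0,\Sigma_{-1/(m-1)})$. Then $\Pr[\max_i\xi_i\le s]\ge\Pr[\max_i\xi_i'\le s]$ for every real $s$. The inequality is strict if $s>0$ and $G\ne\Sigma_{-1/(m-1)}$.
\end{theorem}

\begin{corollary}\label{cor:compare}
Let $R\succeq\eta J$ be an $m\times m$ correlation matrix, where $\eta\in[0,1]$, and let $\rho=(m\eta-1)/(m-1)$. Then $V(R)\ge V_m(\rho)$. The inequality is strict if $0<\eta<1$ and $R\neq\Sigma_\rho$.
\end{corollary}
\begin{proof}
If $\eta=1$ then $R=J$. Otherwise $R=\eta J+(1-\eta)G$ for a correlation matrix $G$. Thus $V(R)=2^m\Pr[\max_i\xi_i\le\sqrt{\eta/(1-\eta)}\,Z]$, where $Z$ is an independent standard Gaussian. Condition on $Z$ and apply Theorem~\ref{thm:Mul}, noting that $\eta J+(1-\eta)\Sigma_{-1/(m-1)}=\Sigma_\rho$.
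\end{proof}

The next lemma is proved in the appendix, without using Theorem~\ref{thm:Mul}. Bakshi~\cite{Bak} proved the first inequality with $c_0=0$, for all positive definite $R$, by a different method.

\begin{lemma}\label{lem:orthant}
There are absolute constants $c_0,\delta_0>0$ such that the following holds for every $m\times m$ correlation matrix $R=I+B$.
\begin{enumerate}
\item If the eigenvalues of $R$ lie in $[2/3,5]$, then
\[\log V(R)\ge\frac{m-\one^TR^{-1}\one}{\pi}+c_0\|B\|_F^2.\]
\item If $\delta=\|B\|_F+|B\one|\le\delta_0$, then
\[\log V(R)\ge\frac{\one^TB\one}{\pi}+\frac{\|B\|_F^2-2|B\one|^2}{\pi^2}-O(\delta^3).\]
\end{enumerate}
\end{lemma}

\subsection{Useful facts}

\begin{lemma}\label{lem:tangent}
For $m\ge4$, the function $V_m$ is convex on $[0,1]$. On $[-\frac1{m-1},1]$ it satisfies
$V_m(\rho)\ge1+\frac{m(m-1)}\pi\rho$, with equality only at $\rho=0$.
\end{lemma}
\begin{proof}
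Conditioned on two coordinates, the others have correlation $\rho'=\rho/(1+2\rho)$. So Plackett's formula~\cite{Pla} gives, in the interior of the interval,
\[
V_m'(\rho)=\frac{m(m-1)}{\pi}\cdot\frac{V_{m-2}(\rho')}{\sqrt{1-\rho^2}} .
\]
By Slepian's inequality~\cite{Sle}, $V(R)$ is nondecreasing in the off-diagonal entries of $R$. Hence the last fraction equals $1$ at $\rho=0$ and is strictly increasing for $\rho\ge0$. For $\rho<0$ we have $\rho'\le\rho$ and $|\rho|\le1/3$. Comparing with a matrix that has a single correlated pair, of correlation $\rho$, we get
\[
V_{m-2}(\rho')\le1+\tfrac2\pi\arcsin\rho\le1-\tfrac2\pi|\rho|<\sqrt{1-\rho^2}.
\]
So the fraction is less than $1$ for $\rho<0$. Integrate from $V_m(0)=1$.
\end{proof}

\begin{fact}[see \cite{Tre,CMM}]\label{fact:reduce}
MAX-$k$-CSP reduces to MAX-$k$-AND, and MAX-$k$-AND reduces to MAX-$(k+1)$-EQUAL, with no loss in the approximation ratio.
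\end{fact}
\begin{proof}
Regard each predicate as a function of exactly $k$ variables, and replace it by one conjunction for each satisfying assignment. Next introduce one new variable $x_0$, and replace each conjunction by the constraint that its literals all equal $x_0$. Negating all variables preserves these constraints, so we may take $x_0=1$.
\end{proof}

By a \emph{test} we mean a distribution $\mu$ on $\{-1,1\}^k$ with $\E x=0$. Its \emph{matrix} is $\Sigma=\E xx^T$. Section~\ref{sec:ug} shows that $V^*(\Sigma)$ controls its soundness.

\section{Dictatorship test for MAX-$m$-EQUAL}\label{sec:eqtest}

\begin{proposition}\label{prop:eqtest}
For even $m$ and $c\in[1/m,1]$ there is a test $\mu$ on $\{-1,1\}^m$ with $\mu(\one)+\mu(-\one)=c$ and $2^{1-m}V^*(\Sigma)=s_m(c)$. For $c=1/m$ its matrix is $I$.
\end{proposition}
\begin{proof}
With probability $c$ output a uniform element of $\{\one,-\one\}$. Otherwise output a uniform string with coordinate sum $0$. All pairwise correlations equal $c-\frac{1-c}{m-1}=\frac{mc-1}{m-1}\ge0$, so Theorem~\ref{thm:IM} applies.
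\end{proof}

\section{Dictatorship tests for MAX-$k$-AND}\label{sec:andtest}

In this section $k\ge4$ is even, and $D=\{x\in\{-1,1\}^k:\sum_ix_i\in\{k,0,-2\}\}$. The pairwise independent test of \cite{DM} gives the sums $k,0,-2$ the probabilities $\frac1{k+2},\frac12,\frac k{2k+4}$, and is uniform given the sum. Our tests are also supported on $D$. With $s=\sum_ix_i$, the polynomial $s(s+2)$ vanishes on $D\setminus\{\one\}$. So a test on $D$ with matrix $I+A$ satisfies
\begin{equation}\label{eq:complete}
\mu(\one)=\frac1{k+2}\Bigl(1+\frac{\one^TA\one}{k}\Bigr).
\end{equation}

\subsection{A test for every even $k$}

\begin{proposition}\label{prop:small}
There is a test with $V^*(\Sigma)/\mu(\one)<k+2$.
\end{proposition}
\begin{proof}
We first check that the functions $1$, $x_i$ and $x_ix_j$ ($i<j$) are linearly independent on $D$. Suppose that $c+\sum c_ix_i+\sum_{i<j} c_{ij}x_ix_j$ vanishes on $D$, and put $c_{ji}=c_{ij}$. Exchanging coordinates $i$ and $j$ at a point where they differ gives
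\[
c_i-c_j+\sum_{l\ne i,j}(c_{il}-c_{jl})x_l=0\qquad\text{whenever }\sum_{l\ne i,j}x_l\in\{0,-2\}.
\]
For each $l$, two such points differ only in coordinate $l$. Hence $c_{il}=c_{jl}$, and then $c_i=c_j$. The polynomial is therefore a quadratic in $s$ with three roots, so it is zero.

The test of \cite{DM} is positive on all of $D$. By linear independence, every correlation matrix close enough to $I$ is thus the matrix of a test on $D$. For small $\delta>0$ take $A_{12}=A_{21}=\delta+\delta^3$ and $A_{34}=A_{43}=-\delta$, with all other entries zero. By \eqref{eq:complete}, $\mu(\one)=(1+2\delta^3/k)/(k+2)$.

For admissible $f$ put $S(\rho)=\sum_d\rho^d\|f_d\|_2^2$, an odd function of $\rho$. If $0\le\rho\le2\delta\le1/2$, then $S(\rho)\ge\rho w$ and $S'(\rho)\le w+12\delta^2$. Therefore
\[
V(\Sigma,f)=\bigl(1+S(\delta+\delta^3)\bigr)\bigl(1-S(\delta)\bigr)\le1+\delta^3(w+12\delta^2)-\delta^2w^2\le1+12\delta^5+\delta^4/4 .
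\]
For small $\delta$ this is less than $1+2\delta^3/k$.
\end{proof}

\subsection{An asymptotically optimal test}

\begin{proposition}\label{prop:large}
For all large even $k$ there is a test with
\[
\mu(\one)=\frac{1+6/k^2}{k+2}\qquad\text{and}\qquad V^*(\Sigma)\le1+\frac3{k^2}+O(k^{-5/2}).
\]
\end{proposition}

We describe $\Sigma$ through its Gaussian vectors. Split $[k]$ into blocks $S_+,S_-,S_0$ of size $N=\lfloor k/4\rfloor$ and a block $S_*$ of size $M=k-3N$. Let $K$ be a large absolute constant, and define $\beta,\alpha,\rho,\gamma>0$ by
\[
\beta=2-Kk^{-1/2},\qquad\alpha^2=\frac1{2N},\qquad\rho^2=\frac\beta N,\qquad M(M-1)\gamma^2=1+\frac6k .
\]
Take independent standard Gaussian vectors $G_*$, $G_j$ ($j\in S_0$) and $Z_i$ ($i\in[k]$). Put $W=N^{-1/2}\sum_{j\in S_0}G_j$ and
\[
X_i=\begin{cases}\pm\alpha W+\sqrt{1-\alpha^2}\,Z_i& i\in S_\pm,\\
\rho G_i+\sqrt{1-\rho^2}\,Z_i& i\in S_0,\\
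\gamma G_*+\sqrt{1-\gamma^2}\,Z_i& i\in S_*.\end{cases}
\]
Let $\Sigma=I+A$ be the resulting correlation matrix. The row sums of $A$ are $-\alpha^2\pm\alpha\sqrt\beta$ on $S_\pm$, zero on $S_0$, and $(M-1)\gamma^2$ on $S_*$. Hence $\one^TA\one=6/k$. In view of \eqref{eq:complete}, the proposition follows from the next two lemmas.

\begin{lemma}[Completeness]
For a suitable $K$ and all large even $k$, $\Sigma$ is the matrix of a test on $D$.
\end{lemma}
\begin{proof}
Let $a=(1+6/k^2)/(k+2)$ and $\theta=a/(1-a)$, so that $1-k\theta=O(1/k)$. We construct a random $y\in\{-1,1\}^k$ such that $\zeta=1+\sum_iy_i$ lies in $\{-1,1\}$ and
\begin{equation}\label{eq:moments}
\E y=-\theta\one,\qquad\Cov(y)=(1+\theta)(\Sigma-\theta J).
\end{equation}
Outputting $\one$ with probability $a$, and $y$ otherwise, then gives mean $0$ and second moment matrix $\Sigma$.

Let $\sigma\in\R^3$ list the sums of $y$ over $S_+,S_-,S_0$, and let $d=(1,-1,0)^T$. The moments \eqref{eq:moments} prescribe
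\begin{gather*}
\E\zeta=1-k\theta,\qquad\Var\zeta=1-(1-k\theta)^2,\qquad\E\sigma=-\theta N\one,\\
\frac{\Cov(\sigma)}N=I+\frac{dd^T}2-\frac J4+O(k^{-1/2}),\qquad\frac{\Cov(\sigma,\zeta)}{\sqrt N}=\sqrt{\beta/2}\;d+O(k^{-1/2}).
\end{gather*}
The formula for $\Var\zeta$ uses $(1+\theta)\one^T\Sigma\one=\theta k(k+2)$, and the error terms are bounded independently of $K$. In terms of these prescribed values put $b=\Cov(\sigma,\zeta)/\Var\zeta$ and $C=\Cov(\sigma)-(\Var\zeta)\,bb^T$. Then
\[
C/N=I-\tfrac{\beta-1}2dd^T-\tfrac14J+O(k^{-1/2}).
\]
The main term has eigenvalues $2-\beta$, $1/4$ and $1$. So for large $K$ we have $C\succeq Nk^{-1/2}I\succeq I$.

Draw a sign $\zeta$ with mean $1-k\theta$; it has the prescribed variance. Draw $\omega\in\{-1,1\}^3$ uniformly and independently, and set
\[
\tilde\sigma=-\theta N\one+b(\zeta-\E\zeta)+(C-I)^{1/2}\omega .
\]
Round the coordinates of $\tilde\sigma$ independently to $N+2\mathbb Z$, with errors of mean $0$, variance exactly $1$ and magnitude at most $4$. To do this, round without bias to one of the two nearest points, which has variance at most $1$, and then add an independent symmetric step in $\{0,\pm2\}$. Call the result $\sigma$. The pair $(\sigma,\zeta)$ has the prescribed means and covariances.

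Assign to $S_*$ the sum $\zeta-1-\one^T\sigma$. It has the parity of $M$, because $k$ is even. All four block sums are always $O(\sqrt k)$, so some $y\in\{-1,1\}^k$ has these sums; choose one uniformly. The actual moments of $y$ and those in \eqref{eq:moments} are both invariant under permutations within blocks. Both give $\E y_i^2=1$, and they agree on the block sums. Hence they are equal.
\end{proof}

\begin{lemma}[Soundness]
For large $k$, every admissible $f$ satisfies $V(\Sigma,f)\le1+3/k^2+O(k^{-5/2})$.
\end{lemma}
\begin{proof}
Put $\Err=k^{-1/2}(w+1/k)^2$. Integrating out the $Z_i$ and using that $f$ is odd, we get $V(\Sigma,f)=\E[\Pi\Psi]\cdot\E(1+T_\gamma f)^M$, where
\[
\Pi=\prod_{j\in S_0}\bigl(1+T_\rho f(G_j)\bigr),\qquad\Psi=\bigl(1-T_\alpha f(W)^2\bigr)^N .
\]
Write $H=\alpha^{-1}T_\alpha f(W)=L+P$ with $L=\ell(W)\sim N(0,w)$. Then $\E LP=0$, and $\|P\|_8=O(1/k)$ by \eqref{eq:hyper}. Since $N\alpha^2=1/2$,
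\begin{equation}\label{eq:psi}
1-H^2/2\le\Psi\le e^{-H^2/2},\qquad\text{and so}\qquad\|1-\Psi\|_2=O(w+k^{-2}).
\end{equation}

\emph{Step 1: replacing $\Pi$ by an exponential.} Let
\[
\Pi_0=e^{\sqrt\beta L-\beta w/2}=\prod_{j\in S_0}e^{\rho\ell(G_j)-\rho^2w/2},\qquad\Pi_1=\prod_{j\in S_0}\bigl(1+\rho\ell(G_j)\bigr).
\]
Put $y=\rho^2w$ and $x=\|T_\rho f\|_2^2\in[y,y+\rho^6]$. We have $\E\Pi_0^2=e^{Ny}$ and $\E\Pi_0\Pi_1=\E\Pi_1^2=(1+y)^N$. Therefore $\|\Pi_0-\Pi_1\|_2^2=O(Ny^2)=O(w^2/k)$.

Now expand $\Pi-\Pi_1$ over subsets of $S_0$. The terms are orthogonal, and a subset of size $j$ contributes squared norm $x^j-y^j$. The part that is even under negating all the $G_j$ comes from subsets of even size. Its squared norm is at most
\[
\sum_{j\ge2}\binom Nj(x^j-y^j)\le N(x-y)\bigl((1+x)^{N-1}-1\bigr)=O\bigl(k^{-2}(w+k^{-2})\bigr).
\]
Hence the even part of $\Pi-\Pi_0$ has norm $O(k^{-1/2}(w+1/k))$. The function $1-\Psi$ is even, and $\E\Pi=\E\Pi_0=1$. By \eqref{eq:psi} and Cauchy--Schwarz,
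\[
\E[\Pi\Psi]=\E[\Pi_0\Psi]+O(\Err).
\]

\emph{Step 2: replacing $H$ by $L$.} Taylor's theorem for $s\mapsto e^{-s/2}$ on $[0,\infty)$, between $L^2$ and $H^2$, gives
\[
e^{-H^2/2}\le e^{-L^2/2}(1-LP)+L^2P^2+P^4/4 .
\]
Since $\|\Pi_0\|_2=O(1)$, the last two terms contribute $O(wk^{-2}+k^{-4})=O(\Err)$ when integrated against $\Pi_0$. Since $LP$ is even and has mean zero,
\[
\E\bigl[\Pi_0e^{-L^2/2}LP\bigr]=\E\Bigl[\Bigl(\cosh(\sqrt\beta L)\,e^{-(\beta w+L^2)/2}-1\Bigr)LP\Bigr].
\]
The expression in parentheses is $O(w+L^2)$ pointwise, so this is $O(w^{3/2}/k)=O(\Err)$. Finally, under the density $\Pi_0$ the variable $L$ has law $N(\sqrt\beta w,w)$. Computing $\E[\Pi_0e^{-L^2/2}]$, we conclude that
\begin{equation}\label{eq:first}
\E[\Pi\Psi]\le(1+w)^{-1/2}\exp\Bigl(-\frac{\beta w^2}{2(1+w)}\Bigr)+O(\Err).
\end{equation}

\emph{Step 3: the block $S_*$.} We have $\E(1+T_\gamma f)^M=\sum_{j\text{ even}}\binom Mj\E(T_\gamma f)^j$. Here $M\gamma\le2$, and $\gamma^2j=O(1/k)$ for $j\le M$. We compare each term with the corresponding term for $\gamma\ell$. For $j=2$ the difference is at most $M^2\gamma^6=O(k^{-4})$. For even $j\ge4$, \eqref{eq:hyper} and $\|\ell\|_j\le\sqrt{jw}$ give
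\[
\E(T_\gamma f)^j-\gamma^j\E\ell^j\le j(\gamma\sqrt j)^{j+2}(\sqrt w+\gamma^2j)^{j-1}\le(2\gamma)^jj^{j/2+2}\cdot O\bigl(k^{-2}(\sqrt w+1/k)^3\bigr).
\]
As $\sum_j4^jj^{j/2+2}/j!<\infty$, the total difference is $O(\Err)$. Thus
\begin{equation}\label{eq:second}
\E(1+T_\gamma f)^M\le\sum_{i}\frac{M!}{(M-2i)!}\,\frac{(\gamma^2w/2)^i}{i!}+O(\Err)\le e^{(1+6/k)w/2}+O(\Err).
\end{equation}

\emph{Step 4: maximizing over $w$.} Multiplying \eqref{eq:first} and \eqref{eq:second} gives $V(\Sigma,f)\le e^{\phi(w)}+O(\Err)$, where
\[
\phi(w)=\frac{3w}k+\frac{w-\log(1+w)}2-\frac{\beta w^2}{2(1+w)} .
\]
If $100/k\le w\le1$, then $\phi(w)\le(0.03+\frac14-\frac\beta4)w^2\le-w^2/5$ and $\Err=O(k^{-1/2}w^2)$. So $V(\Sigma,f)\le1$ for large $k$. If $w\le100/k$, then $\Err=O(k^{-5/2})$ and
\[
\phi(w)=\frac{3w}k-\frac{3w^2}4+O(k^{-5/2})\le\frac3{k^2}+O(k^{-5/2}).\qedhere
\]
\end{proof}

\section{Unique Games hardness from dictatorship tests}\label{sec:ug}

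The following conversion is standard \cite{KKMO,Rag,DM}.

\begin{proposition}\label{prop:ug}
Let $\mu$ be a test on $\{-1,1\}^k$ with matrix $\Sigma$, and let $\epsilon>0$. Assuming the UGC, it is NP-hard to distinguish
\begin{itemize}
\item for MAX-$k$-AND, value at least $\mu(\one)-\epsilon$ from value at most $2^{-k}V^*(\Sigma)+\epsilon$;
\item for MAX-$k$-EQUAL, value at least $\mu(\one)+\mu(-\one)-\epsilon$ from value at most $2^{1-k}V^*(\Sigma)+\epsilon$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix a small $\eta>0$. Draw a $k\times n$ matrix with independent columns from $\mu$, and call its rows $x^1,\dots,x^k$. Resample each entry uniformly with probability $\eta$. Given an odd function $f$ on $\{-1,1\}^n$, apply the predicate to the values of $f$ on the resampled rows. A dictator passes with probability at least $\mu(\one)-k\eta$ for AND, and at least $\mu(\one)+\mu(-\one)-k\eta$ for EQUAL.

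Let $f$ take values in $[-1,1]$, read as expectations of independent signs, and let $Q=\sum_S(1-\eta)^{|S|}\hat f(S)\prod_{i\in S}x_i$. The AND test accepts with probability $2^{-k}\E\prod_i(1+Q(x^i))$. We use the invariance principle \cite{Mos,IM} in the following form. For each Lipschitz $\Phi:\R^k\to\R$ there is $\tau=\tau(\Phi,\mu,\eta,\epsilon)>0$ such that, if all influences of $Q$ are at most $\tau$, then
\[
\bigl|\E\Phi(Q(x^1),\dots,Q(x^k))-\E\Phi(Q(X_1),\dots,Q(X_k))\bigr|\le\epsilon/4 .
\]
Take $\Phi(z)=2^{-k}\prod_i(1+[z_i])$, where $[\cdot]$ is truncation to $[-1,1]$. The function $[Q]$ is admissible, so the acceptance probability is at most $2^{-k}V^*(\Sigma)+\epsilon/4$. For EQUAL, add the same bound for $-f$.

Now compose with Unique Games as in \cite[Section 5]{DM}: choose a vertex and $k$ independent neighbors, and query their folded long codes. The analysis there uses only the two properties just proved, namely the acceptance probability of dictators and the bound for odd functions with small noisy influences. Because of the resampling, constraints with a repeated variable have negligible weight when the label set is large, and we discard them.
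\end{proof}

Propositions~\ref{prop:eqtest} and~\ref{prop:ug} prove part 2 of Theorem~\ref{thm:equal}; for the ratio take $c=1/m$. For even $k$, Propositions~\ref{prop:small} and~\ref{prop:large} give tests for which $V^*(\Sigma)/\mu(\one)$ is, respectively, less than $k+2$ and at most
\[
(k+2)\,\frac{1+3/k^2+O(k^{-5/2})}{1+6/k^2}=k+2-\frac3k+O(k^{-3/2}).
\]
With Proposition~\ref{prop:ug} and Fact~\ref{fact:reduce}, this proves the hardness statements of Theorem~\ref{thm:even}.

\section{Approximation algorithms}\label{sec:alg}

By Fact~\ref{fact:reduce} it is enough to treat MAX-$m$-EQUAL, with $m=k+1$. The generic SDP has a unit vector $v_i$ for each variable; the negated literal gets $-v_i$. For each constraint $e$ it has a distribution $\mu_e$ on the values $x\in\{-1,1\}^m$ of the literals of $e$. It requires that $\Sigma_e=\E_{\mu_e}xx^T$ be the Gram matrix of the vectors of these literals. It maximizes the weighted average $\E_ea_e$, where $a_e=\mu_e(\one)+\mu_e(-\one)$. This is a relaxation, and
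\[
\Sigma_e\succeq a_eJ .
\]
We analyze an optimal solution. Solving the SDP to small additive error accounts for the $\epsilon$ in our statements.

\subsection{Rounding algorithm}

Fix $t\in(0,1]$. Draw a standard Gaussian vector $g$ and independent standard Gaussians $\xi_i$, and set
\[
x_i=\sgn\bigl(\sqrt t\,\langle g,v_i\rangle+\sqrt{1-t}\,\xi_i\bigr).
\]
The case $t=1$ is hyperplane rounding, and $t=\pi/m$ is the choice in~\cite{Bak}. Constraint $e$ is satisfied with probability $2^{1-m}V(R_e)$, where $R_e=t\Sigma_e+(1-t)I$. Since $I\succeq J/m$,
\begin{equation}\label{eq:eta}
R_e\succeq\frac{1+t(ma_e-1)}m\,J .
\end{equation}

\subsection{Even arity}

\begin{proof}[Proof of Theorem~\ref{thm:equal}, part 1, and of Corollary~\ref{cor:odd}]
Take $t=1$, and let $c^*$ be the SDP value. Orthonormal vectors, with every $\mu_e$ equal to the test of Proposition~\ref{prop:eqtest} for $c=1/m$, form a feasible solution. Hence $c^*\ge1/m$.

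Extend $s_m$ to $[0,1/m]$ by the formula $2^{1-m}(1+\frac m\pi(mc-1))$. By Lemma~\ref{lem:tangent}, the extended function is convex and increasing on $[0,1]$. By that lemma and Corollary~\ref{cor:compare}, constraint $e$ is satisfied with probability at least $s_m(a_e)$. Jensen's inequality shows that the expected value is at least $s_m(c^*)$, which is at least $s_m(c)$ if the instance has value at least $c$. Moreover, since $m>\pi$ and $mc^*\ge1$,
\[
s_m(c^*)\ge2^{1-m}\Bigl(1+\frac m\pi(mc^*-1)\Bigr)\ge\frac m{2^{m-1}}\,c^* .
\]
Corollary~\ref{cor:odd} now follows from Fact~\ref{fact:reduce}.
\end{proof}

\subsection{Odd arity}

Let $m\geq5$ be odd. Fix any distribution on $\{-1,1\}^m$, and define $\Sigma$, $a$ and $R$ as above. Summed over the constraints, the next two propositions give the algorithmic statements of Theorem~\ref{thm:even}.

\begin{proposition}
For $t=\pi/m$ there is $\epsilon_m>0$, depending only on $m$, such that $V(R)\ge(m+\epsilon_m)a$.
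\end{proposition}
\begin{proof}
By \eqref{eq:eta}, Corollary~\ref{cor:compare} and Lemma~\ref{lem:tangent}, we have $V(R)\ge1+\frac m\pi t(ma-1)=ma$. Equality would force $a=1/m$ and $\Sigma=I$. Since $|\sum_ix_i|\ge1$ always, this would give $m=\E(\sum_ix_i)^2\ge am^2+1-a>m$, which is absurd. So $V(R)-ma$ is a positive continuous function on the compact set of distributions. Let $\epsilon_m$ be its minimum.
\end{proof}

\begin{proposition}
For large odd $m$ and $t=\pi/(m-1)$,
\[
V(R)\ge\Bigl(1-\frac3{m^2}-O(m^{-3})\Bigr)(m+1)a .
\]
\end{proposition}
\begin{proof}
Write $\Sigma=I+A$, so that $R=I+tA$, and put
\[
F=\|A\|_F,\qquad r=A\one,\qquad u=ma-1,\qquad v=(m+1)a-1=u+a .
\]
The eigenvalues of $R$ lie in $[1-t,1+\pi]\subset[2/3,5]$, and $V(R)>0$. We may assume that $V(R)\le1+v$, since otherwise there is nothing to prove. Lemma~\ref{lem:orthant}(1) then gives
\begin{equation}\label{eq:bad}
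\frac{m-\one^TR^{-1}\one}\pi+c_0t^2F^2\le\log(1+v).
\end{equation}

Let $\Sigma_0=\Sigma-aJ$, so that $0\preceq\Sigma_0\preceq\Sigma$, and let $z=\Sigma_0\one=r-u\one$. The number $\one^Tz$ is the contribution of the nonconstant strings to $\E(\sum_ix_i)^2$. Because $m$ is odd, $\one^Tz=1-a+\Delta$ with $\Delta\ge0$. It follows that
\begin{equation}\label{eq:parity}
\one^TA\one=(m-1)v+\Delta,\qquad|z|^2\le\|\Sigma_0\|_{\rm op}\,\one^T\Sigma_0\one\le(1+F)(1+\Delta).
\end{equation}

\emph{Step 1: $u,v=O(m^{-1/2})$ and $F=O(\sqrt m)$.} Evaluating \eqref{eq:eta} on the vector $R^{-1}\one$ gives $\one^TR^{-1}\one\le m/(1+tu)$. Hence
\[
\frac{m-\one^TR^{-1}\one}\pi\ge\frac m{m-1}\cdot\frac u{1+tu}\ge\frac u{1+tu}-O(1/m).
\]
Also $\log(1+v)=\log(1+u)+\log(1+1/m)$. So \eqref{eq:bad} gives
\[
\Bigl(\frac u{1+tu}-\log(1+u)\Bigr)+c_0t^2F^2=O(1/m).
\]
For $-1<u\le20$ the term in parentheses is at least $u^2/42-2tu^2$. For $20\le u\le m-1$ it is at least $u/5-\log(1+u)>1/2$. This proves the claim, and shows also that $a=O(1/m)$.

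\emph{Step 2: $u,v,\Delta=O(1/m)$ and $F=O(1)$.} The identity $R^{-1}=I-tA+t^2AR^{-1}A$ and \eqref{eq:parity} give
\[
\frac{m-\one^TR^{-1}\one}\pi=v+\frac\Delta{m-1}-\frac{t^2}\pi\,r^TR^{-1}r .
\]
Here $r^TR^{-1}r=O(|z|^2+mu^2)=O((1+F)(1+\Delta)+mv^2)$. By Step 1, $v-\log(1+v)\ge v^2/3$. So \eqref{eq:bad} yields
\[
v^2+\frac\Delta m+\frac{F^2}{m^2}=O\Bigl(\frac{(1+F)(1+\Delta)}{m^2}+\frac{v^2}m\Bigr).
\]
Since $F=O(\sqrt m)$, the terms on the right involving $\Delta$ and $v^2$ can be absorbed into the left. The left side is thus $O((1+F)/m^2)$. This forces $F=O(1)$, and the other bounds follow.

\emph{Step 3: the second-order term.} By \eqref{eq:parity} and Step 2,
\[
|r|^2=|z|^2+2u\,\one^Tz+mu^2\le1+F+O(1/m).
\]
So Lemma~\ref{lem:orthant}(2) applies to $B=tA$ with $\delta=O(1/m)$, and gives
\[
\log V(R)\ge v+\frac{F^2-2F-2}{(m-1)^2}-O(m^{-3})\ge\log(1+v)-\frac3{m^2}-O(m^{-3}).\qedhere
\]
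\end{proof}

\section{Conclusion}

Under the UGC, the thresholds of MAX-$k$-CSP and MAX-$(k+1)$-EQUAL are now known exactly for all odd $k\geq3$. For even $k$ they are known up to a factor $1+O(k^{-5/2})$. The proof of Theorem~\ref{thm:equal} also explains why MAX-3-EQUAL behaves differently from the higher arities: the slope $m/\pi$ exceeds $1$ only from $m=4$ on.

The exact threshold for even $k$ remains open, beginning with MAX-4-AND. By Theorem~\ref{thm:even}, no test based on a pairwise independent distribution can attain it, since such a test has $\mu(\one)\le1/(k+2)$ and $V^*(I)=1$.

\appendix
\section{Proof of the orthant inequality}

We prove Lemma~\ref{lem:orthant}. Let $p=2/\pi$, and let $Y$ be the vector of absolute values of $m$ independent standard Gaussians. Then $Y=\sqrt p\,\one+\xi$, where the $\xi_i$ are independent, centered and subgaussian, with variance $1-p$. For a symmetric matrix $C$ put
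\[
Q_C=\tfrac12\bigl(Y^TCY-\E Y^TCY\bigr)=\sqrt p\,\xi^TC\one+\tfrac12\bigl(\xi^TC\xi-(1-p)\tr C\bigr).
\]
Take $C=I-R^{-1}$. Integrating the density of $N(0,R)$ over the positive orthant gives
\[
V(R)=(\det R)^{-1/2}\,\E e^{Y^TCY/2}.
\]
We have $\E YY^T=(1-p)I+pJ$, and the eigenvalues $\lambda_j$ of $R$ satisfy $\sum_j(\lambda_j-1)=0$. Therefore
\begin{equation}\label{eq:identity}
\log V(R)=\frac{m-\one^TR^{-1}\one}\pi+\frac12\sum_jh(\lambda_j)+\log\E e^{Q_C},
\end{equation}
where
\[
h(\lambda)=-\log\lambda+(1-p)\Bigl(1-\frac1\lambda\Bigr)+p(\lambda-1),\qquad h'(\lambda)=\frac{(\lambda-1)(p\lambda+p-1)}{\lambda^2}.
\]

\emph{Part 1.} On $[2/3,5]$ we have $p\lambda+p-1\ge\frac53p-1>0$. Since $h(1)=0$, it follows that $h(\lambda)\ge2c_0(\lambda-1)^2$ on this interval, for an absolute $c_0>0$. The last term of \eqref{eq:identity} is nonnegative by Jensen's inequality, and $\sum_j(\lambda_j-1)^2=\|B\|_F^2$.

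\emph{Part 2.} We have $C=B-BR^{-1}B$ and $h(1+x)=(p-\frac12)x^2+O(|x|^3)$ for small $x$. So the first two terms of \eqref{eq:identity} add up to
\[
\frac{\one^TB\one}\pi-\frac p2|B\one|^2+\frac{2p-1}4\|B\|_F^2+O(\delta^3).
\]
The Hoeffding and Hanson--Wright inequalities~\cite{RV} give $\|Q_{C'}\|_3=O(|C'\one|+\|C'\|_F)$ for every symmetric $C'$. Hence $\|Q_B\|_3=O(\delta)$ and $\|Q_C-Q_B\|_3=O(\delta^2)$. Since $e^x\ge1+x+x^2/2+x^3/6$ for all real $x$,
\[
\log\E e^{Q_C}\ge\tfrac12\E Q_B^2-O(\delta^3)=\frac{p(1-p)}2|B\one|^2+\frac{(1-p)^2}4\|B\|_F^2-O(\delta^3).
\]
The equality holds because $B$ has zero diagonal. After adding the last two displays, the coefficient of $|B\one|^2$ is $-p^2/2=-2/\pi^2$, and that of $\|B\|_F^2$ is $p^2/4=1/\pi^2$. \qed

\end{document}
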